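\documentclass[letterpaper]{article}
\usepackage[small]{titlesec}
\usepackage{theorem,amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{change}
\allowdisplaybreaks
\renewcommand{\H}{\mathbb H}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\ee}{{\mathfrak e}}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\rep}{{\rm rep}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\im}{{\rm Im}}
\newcommand{\T}[1]{{}^t\!{#1}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}
\newenvironment{proof}{\vspace{1ex}\noindent\emph{Proof.}\hspace{0.5em}}{\qed\vspace{2ex}}

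\newtheorem{lemma}{Lemma.}[section]
\newtheorem{theorem}[lemma]{Theorem.}
\newtheorem{corollary}[lemma]{Corollary.}
\newtheorem{proposition}[lemma]{Proposition.}
\newtheorem{remark}[lemma]{Remark.}

\begin{document}

\title{A descent for Fourier--Jacobi coefficients and the growth of Fourier coefficients of Siegel cusp forms of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Fourier coefficients of a Siegel cusp form of degree $n$, weight $k$ and full level satisfy $a(T)\ll(\det T)^{k/2-n/11+\sqrt n}$. The published savings over Hecke's exponent $k/2$ tend to zero as $n$ grows, and no saving can exceed $(n+1)/4$. For $T$ with comparable successive minima we replace $n/11$ by $n/10$, and by $11n/96$ if moreover $\det(2T)$ is cube-free. The main ingredient is a descent on the determinant of the index of a Fourier--Jacobi coefficient. It gives the Ramanujan--Petersson bound for indices of every size up to $n/3$, with a loss of $O(\sqrt n)$ in the exponent. All results are unconditional.
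\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The conjecture of Resnikoff and Salda\~na}

Let $F$ be a non-zero cusp form of weight $k$ for $\Sp(2n,\Z)$, and write
$$
 F(Z)=\sum_{T\in\Lambda_n}a(F,T)\,e^{2\pi i\,\tr(TZ)},
$$
where $\Lambda_n$ is the set of positive definite half-integral matrices of size $n$. We say that $\delta$ is an admissible \emph{saving} if
\begin{equation}\label{e:saving}
 a(F,T)\ll_{F,\epsilon}(\det T)^{k/2-\delta+\epsilon}.
\end{equation}
Hecke's argument gives $\delta=0$, and the Rankin--Selberg method shows that $\delta$ cannot exceed $(n+1)/4$; see \cite{BR}. Resnikoff and Salda\~na \cite{RS} conjectured that $\delta=(n+1)/4$ is admissible. For $n=1$ this is Deligne's theorem. For larger $n$ certain lifts have to be excluded.

In degree $2$ the problem is tied to central $L$-values. Dickson, Pitale, Saha and Schmidt \cite{DPSS} formulated an exact version of B\"ocherer's conjecture, now a theorem of Furusawa and Morimoto \cite{FM}. They deduced from it, under GRH, a bound for character sums of the $a(F,T)$ over a class group, and pointed out that this leaves the size of a single coefficient undetermined. The period formula and GRH give $\delta=1/2$; see \cite{CMS}. Unconditionally, Kitaoka \cite{Ki} obtained $\delta=1/4$, Kohnen \cite{Ko1,Ko2} obtained $13/36$, and Wang and Yi \cite{WY} have very recently obtained $5/12$.

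Much less is known in higher degree, where no comparable period formula is available. Breulmann \cite{Bre} has $\delta=1/4$ for $n=3$. For general $n$ and $k>n+1$, B\"ocherer and Kohnen \cite{BK} proved \eqref{e:saving} with
\begin{equation}\label{e:BK}
 \delta=\frac1{2n}+\Big(1-\frac1n\Big)\Big(4(n-1)+4\Big\lfloor\frac{n-1}2\Big\rfloor+\frac2{n+2}\Big)^{-1}\sim\frac2{3n}.
\end{equation}
Smaller weights are treated by Bringmann \cite{Bri}, and Ikeda and Katsurada \cite{IK} obtain $\delta=1/2$ for Duke--Imamo\u{g}lu--Ikeda lifts. The saving \eqref{e:BK} decays with $n$, whereas the conjectured one grows linearly. Our main result recovers, as $n\to\infty$, more than a third of the conjectured saving, for all cusp forms, all weights and all $T$.

\begin{theorem}\label{t:main}
 Let $F$ be a cusp form of weight $k$ for $\Sp(2n,\Z)$, let $T\in\Lambda_n$, and let $\eta>0$.
 \begin{enumerate}
  \item We have
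  $$a(F,T)\ll_F(\det T)^{\frac k2-\frac n{11}+\sqrt n}.$$
  \item If the minimum of $T$ is at least $\eta(\det T)^{1/n}$, then
  $$a(F,T)\ll_{F,\eta}(\det T)^{\frac k2-\frac n{10}+\sqrt n}.$$
  \item If, in addition to the hypothesis of part 2, the matrix $2T$ has rank at least $n-2$ modulo every prime (for example, if $\det(2T)$ is cube-free), then
  $$a(F,T)\ll_{F,\eta}(\det T)^{\frac k2-\frac{11n}{96}+\sqrt n}.$$
 \end{enumerate}
\end{theorem}

\begin{remark}
 This is a theorem about large degree. Its three parts improve on Hecke's bound for $n>121$, $n>100$ and $n>76$ respectively, so it says nothing new about the degree $2$ problem discussed in \cite{DPSS}. It also falls short of the conjecture: the savings are asymptotically $4/11$, $2/5$ and $11/24$ of $(n+1)/4$.
\end{remark}

\subsection{Fourier--Jacobi coefficients of matrix index}

For $1\le j<n$ and $M\in\Lambda_j$, let $\phi_M$ be the Fourier--Jacobi coefficient of $F$ of index $M$. It is a Jacobi cusp form of degree $n-j$. The trivial bound for its Petersson norm is $\langle\phi_M,\phi_M\rangle\ll(\det M)^k$, while its average size is $(\det M)^{k-(j+1)/2}$; see \cite{Ya}. We call $k-(j+1)/2$ the Ramanujan--Petersson exponent. For $n=2$ and $j=1$, Kohnen conjectured that it holds for each individual index; see \cite{PPSS,WY} for recent work.

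\begin{theorem}\label{t:FJ}
 Let $F$ be as above, $1\le j\le n/\sqrt3$ and $M\in\Lambda_j$. Then
 $$
  \langle\phi_M,\phi_M\rangle\ll_F(\det M)^{k-\frac{j+1}2+\theta_j+\sqrt n+2},\qquad
  \theta_j=\begin{cases}0&\text{if }j\le n/3,\\[1ex]\dfrac{(3j-n)^2}{12j}&\text{if }j\ge n/3.\end{cases}
 $$
 For $j\le n/4$ one may replace $\sqrt n+2$ by $4$.
\end{theorem}

Thus, if $j/n$ tends to a limit in $(0,1/3]$, the saving over the trivial bound is asymptotically best possible.

\subsection{The method}

We follow the two-step plan of \cite{Ko1,BK}: bound the norm of $\phi_M$, and then extract $a(F,T)$ from $\phi_M$ with a Poincar\'e series. In those papers $j=n-1$. We take $j$ between $n/2$ and $n/\sqrt3$, and both steps then need different arguments.

For the first step, we control $\langle\phi_M,\phi_M\rangle$ by a weighted count of primitive representations of $M$ by forms of rank $n$. Suppose that $M'$ arises from $M$ by adding a vector. If a representation of $M$ extends to $M'$ in many ways, then two of the extensions are close together. Their difference is a short vector orthogonal to $M$, and adding this vector to $M$ gives an index of the same size as $M'$ and of smaller determinant. Induction on the determinant then bounds the contribution of all such representations at once. This is done in Section \ref{s:descent}.

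For the second step, we estimate the norm of a compactly supported Poincar\'e series for the Weil representation attached to $M$. We sort its terms by the rank of the lower left block, as Kitaoka \cite{Ki} did in degree $2$. The saving comes from the smallness of the matrix coefficients of the Weil representation, and no bounds for Kloosterman sums are needed. This is done in Section \ref{s:poincare}. The two steps are combined in Section \ref{s:global}.

\subsection{Notations}

We write $e(x)=e^{2\pi ix}$ and $A[B]=\T{B}AB$. Inequalities between symmetric matrices refer to the associated quadratic forms. The Siegel upper half space of degree $g$ is $\H_g$, with points $\tau=X+iY$ and invariant measure $d^*\tau=(\det Y)^{-g-1}dX\,dY$. We put $\Gamma_g=\Sp(2g,\Z)$ and denote by $\F_g$ Siegel's fundamental domain, on which $\det Y\gg1$.

The successive minima of a positive definite form are understood as values of the form (squared lengths). We use Minkowski's reduction theory freely; in particular, a reduced matrix is bounded above and below by constant multiples of its diagonal. Implied constants may depend on $n$, $F$ and fixed parameters such as $\sigma,\gamma,\eta,\epsilon$, but never on $T$ or $M$.

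\section{The descent}\label{s:descent}
\subsection{Assumptions and basic facts}\label{s:basic}

We fix a non-zero cusp form $F$ of weight $k$ and degree $n$. Since $F$ is not singular, $k\ge n/2$; see \cite{Fr}. For $T\in\Lambda_n$ put
$$
 \nu(T)=|a(F,T)|^2(\det T)^{-k+\frac{n+1}2}.
$$
This depends only on the $\GL(n,\Z)$-class of $T$. The conjecture of Resnikoff and Salda\~na reads $\nu(T)\ll(\det T)^\epsilon$.

Let $0\le j<n$, $g=n-j$, $w=k-j/2$ and $M\in\Lambda_j$. (The set $\Lambda_0$ consists of the empty matrix, of determinant $1$.) The group $\D=\D_M=\Z^j/2M\Z^j$ has order $\det(2M)$ and carries the non-degenerate pairing $\frac12\T{x}M^{-1}y\in\Q/\Z$. Every $T\in\Lambda_n$ with upper left block $M$ can be written as
\begin{equation}\label{e:block}
 T=\begin{bmatrix}M&R/2\\\T{R}/2&S+\frac14M^{-1}[R]\end{bmatrix},\qquad R\in\Z^{j\times g},\qquad\det T=\det M\det S.
\end{equation}
The coefficient $a(F,T)$ depends only on $S$ and on the class $\mu\in\D^g$ of the columns of $R$. Denote it by $a(\mu,S)$, and set
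$$
 h_M(\tau)=\sum_{\mu\in\D^g}\sum_Sa(\mu,S)\,e(\tr(S\tau))\,\ee_\mu,
$$
where the $\ee_\mu$ form an orthonormal basis of $\C[\D^g]$.

The components of $h_M$ are the coefficients in the theta decomposition of $\phi_M$. We recall the following facts from \cite[Sect.~3]{Zi}. For $\gamma=\mat ABCD\in\Gamma_g$ there is a unitary operator $\omega(\gamma)$ such that
\begin{equation}\label{e:weil}
 h_M(\gamma\tau)=\det(C\tau+D)^w\,\omega(\gamma)h_M(\tau).
\end{equation}
If $j$ is even, $\omega$ is a representation of $\Gamma_g$, the dual of the Weil representation of $\D$. For every $j$ the function $(\det Y)^w|h_M(\tau)|^2$ is $\Gamma_g$-invariant. Up to a constant that depends only on the normalization of measures,
\begin{equation}\label{e:norms}
 \langle\phi_M,\phi_M\rangle=(\det M)^{-g/2}\|h_M\|^2,\qquad\|h_M\|^2=\int\limits_{\F_g}(\det Y)^w|h_M(\tau)|^2\,d^*\tau.
\end{equation}

\subsection{A Dirichlet series attached to the index}

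Let $\rep(T,M)$ be the number of primitive matrices $X\in\Z^{n\times j}$ with $T[X]=M$. For real $\sigma$ define
\begin{equation}\label{e:defP}
 P(M,\sigma)=\sum_{T\in\Lambda_n/\GL(n,\Z)}\frac{\nu(T)\,\rep(T,M)}{|\Aut(T)|}\Big(\frac{\det T}{\det M}\Big)^{-\sigma},\qquad P(M)=P\Big(M,\frac g2+1\Big).
\end{equation}
The definition also makes sense for $j=n$, and then $P(M,\sigma)=\nu(M)$.

The next lemma says that the series \eqref{e:defP} is governed by the terms with $\det T\ll\det M$. It is an $L^2$-version of a principle that underlies Sturm bounds for Jacobi forms; compare \cite{Po}.

\begin{lemma}\label{l:RS}
 Let $0\le j<n$ and $(g+1)/2<\sigma'\le\sigma$. Then $P(M,\sigma)$ is finite, and uniformly for $M\in\Lambda_j$ we have
 $$
  (\det M)^{-k+\frac{n+1}2}\|h_M\|^2\ll P(M,\sigma')\ll P(M,\sigma).
 $$
\end{lemma}
\begin{proof}
The $\GL(n,\Z)$-classes of pairs $(T,X)$, with $X$ primitive and $T[X]=M$, correspond via \eqref{e:block} to the $\GL(g,\Z)$-classes of pairs $(\mu,S)$. Corresponding classes have isomorphic stabilizers. Since $k-\frac{n+1}2=w-\frac{g+1}2$, we get
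$$
 P(M,\sigma)=(\det M)^{-k+\frac{n+1}2}\sum_{(\mu,S)/\GL(g,\Z)}\frac{|a(\mu,S)|^2}{|\Aut(\mu,S)|}(\det S)^{-w-\sigma+\frac{g+1}2}.
$$
Let $E(\tau,\sigma)=\sum(\det Y)^\sigma|\det(C\tau+D)|^{-2\sigma}$ be the Siegel Eisenstein series of degree $g$. Unfolding and Parseval's identity show that the last sum equals
$$
 c(\sigma)\int\limits_{\F_g}(\det Y)^w|h_M(\tau)|^2E(\tau,\sigma)\,d^*\tau,
$$
with $c(\sigma)>0$ independent of $M$. This is an identity in $[0,\infty]$. The gamma integral that occurs converges because $w+\sigma>g$, which follows from $w\ge g/2$.

For $2\sigma>g+1$ the series $\sum|\det(C\tau+D)|^{-2\sigma}$ is bounded on $\F_g$ (see \cite[Sect.~5]{Kl}), and it is at least $1$. Hence
$$
 P(M,\sigma)\asymp(\det M)^{-k+\frac{n+1}2}\int\limits_{\F_g}(\det Y)^{w+\sigma}|h_M(\tau)|^2\,d^*\tau.
$$
As $\det Y\gg1$ on $\F_g$, both inequalities follow. Finally, $\rep(T,M)$ is bounded for fixed $M$. So $P(M,\sigma)$ is finite for large $\sigma$ by Hecke's bound, and therefore for all $\sigma>(g+1)/2$.
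\end{proof}

Our goal in this section is the following bound. Put $G(0)=0$, and let $G$ be the function on $[0,n]$ with $G'(x)=\max(n-2x,\frac{n-x}2)$. Explicitly,
\begin{equation}\label{e:defG}
 G(x)=\begin{cases}x(n-x)&\text{if }x\le n/3,\\ \frac{n^2}3-\frac{(n-x)^2}4&\text{if }x\ge n/3.\end{cases}
\end{equation}

\begin{theorem}\label{t:P}
 For $1\le j\le n/\sqrt3$ and $M\in\Lambda_j$ we have
 $$P(M)\ll(\det M)^{G(j)/j+\sqrt n+2}.$$
 For $1\le j\le n/4$ we have $P(M)\ll(\det M)^{n-j+4}$.
\end{theorem}

\subsection{Adding one vector}

In this subsection $M'\in\Lambda_{j+1}$ has upper left block $M\in\Lambda_j$, and
$$
 g=n-j,\qquad\sigma=\frac g2+1,\qquad N=\det M,\qquad t=\frac{\det M'}{\det M}.
$$
By Lemma \ref{l:RS} (or trivially, if $j+1=n$),
\begin{equation}\label{e:lower}
 P(M')\ll P(M',\sigma).
\end{equation}

Fix a set of representatives for $\D_M$ in $\Z^j$. For positive integers $\ell$ and $u$, let $\mathcal M(\ell,u)$ be the set of all $M''=\mat M{x/2}{\T{x}/2}{*}\in\Lambda_{j+1}$ such that $x$ is one of the representatives, $\ell x=0$ in $\D_M$, and $\det M''=Nu/\ell^2$. The group $\D_M$ has $j$ generators, and $M''$ is determined by $x$ and its determinant. Hence
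\begin{equation}\label{e:torsion}
 |\mathcal M(\ell,u)|\le\ell^j.
\end{equation}

\begin{lemma}\label{l:pack}
 For every $T\in\Lambda_n$ and every real $H\ge1$,
 $$
  3^{-g}\,\rep(T,M')\le H^{g/2}\,\rep(T,M)+\sum_{1\le u<t/H}\Big(\frac tu\Big)^{g/2}\sum_{\ell\ge1}\ \sum_{M''\in\mathcal M(\ell,u)}\rep(T,M'').
 $$
\end{lemma}
\begin{proof}
Fix a primitive representation $X$ of $M$ by $T$. Let $L=\{y\in\Z^n:\T{X}Ty=0\}$. This is a lattice of rank $g$, and the minimum $u$ of $T$ on $L$ is a positive integer.

Consider the vectors $v\in\Z^n$ with $T[(X,v)]=M'$. Their orthogonal projections to $L\otimes\R$ have length $\sqrt t$. The difference of two such vectors lies in $L$, so the projections are at distance at least $\sqrt u$ from each other. Comparing volumes, the number of $v$ is at most
$$
 \big(1+2\sqrt{t/u}\,\big)^g\le3^g\max(1,t/u)^{g/2}.
$$
The $X$ with $u\ge t/H$ therefore account for the first term.

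Suppose that $u<t/H$, and choose $y\in L$ with $T[y]=u$. The primitive closure of $X\Z^j+\Z y$ has a basis $(X,v'')$, with $y=\ell v''+X\lambda$ for some integer $\ell\ge1$ and some $\lambda\in\Z^j$. After changing $v''$ by an element of $X\Z^j$, we may assume that $x=2\,\T{X}Tv''$ is one of our representatives. The relation $\T{X}Ty=0$ gives $\ell x=-2M\lambda$, and $\ell^2\det T[(X,v'')]=\det T[(X,y)]=Nu$. Thus $(X,v'')$ is a primitive representation of an element of $\mathcal M(\ell,u)$. Since it determines $X$, the remaining $X$ account for the second term.
\end{proof}

\begin{corollary}\label{c:trivial}
 If $t\gg1$, then $P(M')\ll t^{g+1}P(M)$.
\end{corollary}
\begin{proof}
Take $H=\max(1,t)$, so that the sum over $u$ is empty, and use \eqref{e:lower}.
\end{proof}

\begin{proposition}\label{p:descent}
 Let $\gamma\ge\gamma'\ge\max(g+1,\frac n2+2)$ be real numbers with
 \begin{equation}\label{e:cond}
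  (j+1)\gamma'-j\gamma\ge\frac g2+1+\frac g{2(\gamma'-g)}.
 \end{equation}
 If $P(M)\ll(\det M)^\gamma$ for all $M\in\Lambda_j$, then $P(M')\ll(\det M')^{\gamma'}$ for all $M'\in\Lambda_{j+1}$.
\end{proposition}
\begin{proof}
For a matrix $M_0$ in $\Lambda_j$ or $\Lambda_{j+1}$ put
$$
 f(M_0)=(\det M_0)^{-\sigma}P(M_0,\sigma)=\sum_T\frac{\nu(T)\,\rep(T,M_0)}{|\Aut(T)|(\det T)^\sigma}.
$$
By \eqref{e:lower} it suffices to find a constant $c_0$ such that
\begin{equation}\label{e:claim}
 f(M')\le c_0(\det M')^{\gamma'-\sigma}\qquad\text{for all }M'\in\Lambda_{j+1}.
\end{equation}
We use induction on the positive integer $\det(2M')$. We may assume that $M'$ is reduced, so that $t\gg1$ and $N\ll t^j$. Apply Lemma \ref{l:pack} with
$$
 H=\max\big(1,(4\cdot3^gt)^{1/(\gamma'-g)}\big)
$$
and sum over $T$. This gives
\begin{equation}\label{e:recursion}
 f(M')\le3^gH^{g/2}f(M)+3^g\sum_{u<t/H}\Big(\frac tu\Big)^{g/2}\sum_{\ell\ge1}\ \sum_{M''\in\mathcal M(\ell,u)}f(M'').
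\end{equation}

Each $M''$ that occurs has determinant $Nu/\ell^2<Nt$, so \eqref{e:claim} holds for it. By \eqref{e:torsion}, the second term in \eqref{e:recursion} is at most
$$
 3^gc_0(Nt)^{\gamma'-\sigma}\sum_{u<t/H}\Big(\frac ut\Big)^{\gamma'-g-1}\sum_{\ell\ge1}\ell^{\,n+2-2\gamma'}
 \le3^gc_0(Nt)^{\gamma'-\sigma}\,\frac{\zeta(2)\,t}{H^{\gamma'-g}}\le\frac{c_0}2(Nt)^{\gamma'-\sigma}.
$$

By the hypothesis on $P(M)$ and by \eqref{e:cond}, the first term is
$$
 \ll t^{\frac g{2(\gamma'-g)}}N^{\gamma-\sigma}\ll t^{\frac g{2(\gamma'-g)}+j(\gamma-\gamma')}N^{\gamma'-\sigma}\ll(Nt)^{\gamma'-\sigma}.
$$
The implied constant here does not depend on $c_0$. Taking $c_0$ to be twice this constant closes the induction.
\end{proof}

\noindent\textbf{\emph{Proof of Theorem \ref{t:P}.}}
Put $\gamma_j=G(j)/j+\sqrt n+2$, where $G(j)/j$ is read as $n$ for $j=0$. The function $G(x)/x$ is decreasing and is at least $n-x$. It is at least $n/2$ for $x\le n/\sqrt3$. So for $j+1\le n/\sqrt3$ we have
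$$
 \gamma_j\ge\gamma_{j+1}\ge\frac n2+2,\qquad\gamma_{j+1}-g\ge\sqrt n+1.
$$
Moreover $G'(x)\ge(n-x)/2$ gives
$$
 (j+1)\gamma_{j+1}-j\gamma_j\ge\frac g2-\frac14+\sqrt n+2\ge\frac g2+1+\frac g{2(\sqrt n+1)}.
$$
Thus Proposition \ref{p:descent} applies with $(\gamma,\gamma')=(\gamma_j,\gamma_{j+1})$. The first assertion follows by induction on $j$; the case $j=0$ is the finiteness statement in Lemma \ref{l:RS}.

For the second assertion take $\gamma_j=n-j+4$. Condition \eqref{e:cond} becomes $g+3-j\ge\frac{2g}3+1$, which holds for $4j\le n+6$.\qed

\medskip
\noindent\textbf{\emph{Proof of Theorem \ref{t:FJ}.}}
By \eqref{e:norms} and Lemma \ref{l:RS}, $\langle\phi_M,\phi_M\rangle\ll(\det M)^{k-\frac{j+1}2-g}P(M)$. Since $G(j)/j=g+\theta_j$, the result follows from Theorem \ref{t:P}.\qed

\section{Poincar\'e series for the Weil representation}\label{s:poincare}

Throughout this section $j$ is even, $2\le j<n$, and $T$ is given by \eqref{e:block}. We put $N=\det M$ and $\Delta=\det T$. We denote by
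$$
 s_1\ge s_2\ge\ldots\ge s_g
$$
the successive minima of $S$, in \emph{decreasing} order. After a change of basis we may assume that $S\asymp\diag(s_1,\ldots,s_g)$. The letter $r$ stands for an integer with $0\le r\le g$, and $\kappa=g-r$. We will prove the following.

\begin{theorem}\label{t:gram}
 Suppose that $\D_M$ can be generated by $j_0$ elements, where $1\le j_0\le j$. Then
 $$
  \nu(T)\ll\Delta^3P(M)\max_{0\le r\le g}\Big(\Delta^{-r/2}\,N^{\alpha_r}\prod_{b=1}^rs_b^{\,g+\frac{r+1}2-b}\Big),\qquad\alpha_r=\frac{\max(j_0-\kappa,0)^2}{8j_0}.
 $$
\end{theorem}

\subsection{Matrix coefficients}

We regard elements of $\D^g$ as columns with entries in $\D$, so that integer matrices act on them from the left. Let $(x,y)\in\Q/\Z$ be the pairing on $\D^g$ induced by that on $\D$. For $C\in\Z^{g\times g}$ put
$$
 \xi(C)=|C\D^g|^{-1/2}.
$$

\begin{lemma}\label{l:weil}
 For $\gamma=\mat ABCD\in\Gamma_g$, every matrix entry of $\omega(\gamma)$ has absolute value at most $\xi(C)$.
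\end{lemma}
\begin{proof}
Up to scalars of modulus one, the generators $\mat1B01$, $\mat U00{\T{U}^{-1}}$ and $\mat0{-1}10$ send $\ee_\mu$ to
$$
 e\big(-\tfrac14\tr(M^{-1}[R]B)\big)\ee_\mu,\qquad\ee_{\T{U}^{-1}\mu},\qquad|\D|^{-g/2}\sum_{\mu'}e((\mu,\mu'))\ee_{\mu'}
$$
respectively, where $R$ represents $\mu$. For $x,y\in\D^g$ define $\pi(x,y)\ee_\mu=e(-(x,\mu))\ee_{\mu+y}$. One checks on the generators that $\omega(\gamma)\pi(x,y)\omega(\gamma)^{-1}$ is a scalar multiple of $\pi(Ax+By,Cx+Dy)$.

The vector $\ee_\mu$ is an eigenvector of every $\pi(x,0)$. Hence the unit vector $\omega(\gamma)\ee_\mu$ is an eigenvector of every $\pi(Ax,Cx)$. The absolute values of its coordinates are therefore constant on the cosets of $C\D^g$, and the lemma follows.
\end{proof}

An element $\rho\in\Sym(r,\Q/\Z)$ is a symmetric bilinear form on $\Z^r$ with values in $\Q/\Z$. Let $B_\rho$ be the quotient of $\Z^r$ by its radical. If $\rho=C_1^{-1}D_1$ for a coprime symmetric pair $(C_1,D_1)$, then $B_\rho\cong\Z^r/C_1\Z^r$. In that case
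\begin{equation}\label{e:xi}
 |B_\rho|=|\det C_1|,\qquad\xi\big(\mat{C_1}000\big)=|\D|^{-r/2}\,|\Hom(B_\rho,\D)|^{1/2}.
\end{equation}
The last factor can be large when $\D$ is far from cyclic. The following lemma controls it on average.

\begin{lemma}\label{l:local}
 We have
 $$
  \sum_{\rho\in\Sym(r,\Q/\Z)}|\Hom(B_\rho,\D)|^{1/2}\,|B_\rho|^{-r-\frac\kappa2-3}\ll N^{\alpha_r}.
 $$
\end{lemma}
\begin{proof}
Let $B$ be a finite abelian group. For a prime $p$ and $i\ge1$, let $\lambda_{p,i}$ and $m_{p,i}$ be the dimensions of $p^{i-1}B/p^iB$ and $p^{i-1}\D/p^i\D$ over $\mathbb F_p$. With products taken over all $p$ and $i$, we have
$$
 |B|=\prod p^{\lambda_{p,i}},\qquad|\Hom(B,\D)|=\prod p^{\lambda_{p,i}m_{p,i}},\qquad|\Aut(B)|\ge\prod p^{\lambda_{p,i}^2-\lambda_{p,i}},
$$
and $B$ carries $\prod p^{\lambda_{p,i}(\lambda_{p,i}+1)/2}$ symmetric bilinear forms.

Each $\rho$ with $B_\rho\cong B$ arises from $|\Aut(B)|$ pairs consisting of a surjection $\Z^r\to B$ and a form on $B$. So there are at most $|B|^{r+3/2}\prod p^{-\lambda_{p,i}^2/2}$ such $\rho$, and together they contribute at most
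$$
 |B|^{-3/2}\prod p^{\lambda_{p,i}(m_{p,i}-\kappa-\lambda_{p,i})/2}.
$$
For $\lambda\ge0$ and $0\le m\le j_0$ we have
$$
 \frac{\lambda(m-\kappa-\lambda)}2\le\frac{\max(m-\kappa,0)^2}8\le\alpha_rm,
$$
the second inequality by convexity in $m$. Hence the contribution of $B$ is at most $|B|^{-3/2}|\D|^{\alpha_r}$. The sum of $|B|^{-3/2}$ over all isomorphism classes is $\prod_{i\ge1}\zeta(3i/2)$, which is finite.
\end{proof}

\subsection{Counting sublattices}

For a positive definite form $E$ with successive minima $e_1\le\ldots\le e_r$, put
$$
 \vartheta(E)=\prod_{a<b}(e_b/e_a)^{1/2}.
$$
Then $\vartheta(E^{-1})\asymp\vartheta(E)$. For any positive definite $W$ of the same size,
\begin{equation}\label{e:frames}
 \#\{U\in\GL(r,\Z):\tfrac12E\le W[U]\le E\}\ll\vartheta(E).
\end{equation}
Indeed, we may assume that $E$ is reduced. If $U_0$ and $U_0U$ both belong to the set, then $E[U]\le2E$, so the $(a,b)$ entry of $U$ is $O((e_b/e_a)^{1/2})$.

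Let $K\subset\Z^g$ be a primitive sublattice of rank $\kappa$. Let $S_K$ be the restriction of $S$ to $K$, let $E_K$ be the form induced on $\Z^g/K$ by orthogonal projection, and put $d_K=\det E_K$. Since $N\det S_K$ is the determinant of a sublattice of $T$,
\begin{equation}\label{e:dK}
 d_K=\frac{\det S}{\det S_K}=\frac\Delta{N\det S_K}\ll\Delta.
\end{equation}

\begin{lemma}\label{l:count}
 Fix $c>0$, and let $K$ run over the primitive sublattices of rank $\kappa$ with $d_K\ge c$. Then
 $$
  \sum_Kd_K^{\,g/2}\ll\Delta^\epsilon\prod_{b=1}^rs_b^{\,g/2},\qquad\sum_Kd_K^{\,g/2}\,\vartheta(E_K)\ll\Delta^\epsilon\prod_{b=1}^rs_b^{\frac g2+\frac{r+1}2-b}.
 $$
\end{lemma}
\begin{proof}
The annihilator $K^\perp\subset\Z^g$ is primitive of rank $r$, and the restriction of $S^{-1}\asymp\diag(s_1^{-1},\ldots,s_g^{-1})$ to it is $E_K^{-1}$. Put $\Theta=s_1\cdots s_r$. Applying \eqref{e:dK} to the span of the last $\kappa$ basis vectors gives $\Theta\ll\Delta$.

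By the Cauchy--Binet formula, the Euclidean covolume of $K^\perp$ is $O((\Theta/d_K)^{1/2})$. By \cite{Sch}, $\Z^g$ has $O(V^g)$ primitive sublattices of a given rank and of covolume at most $V$. So each dyadic range of $d_K$ contributes $O(\Theta^{g/2})$ to the first sum. This proves the first bound.

For the second, let $q_1\le\ldots\le q_r$ be the successive minima of $S^{-1}$ on $K^\perp$. Then $q_bs_b\gg1$ and $\prod_bq_bs_b\asymp\Theta/d_K\ll\Delta$. At the cost of a factor $\Delta^\epsilon$, we may therefore confine each $q_b$ to a dyadic interval.

Starting from a reduced basis and adding multiples of earlier vectors to later ones, we see that $K^\perp$ has $\gg\vartheta(E_K)$ bases $y_1,\ldots,y_r$ with $S^{-1}[y_b]\ll q_b$. Counting all such tuples of vectors in $\Z^g$, we get
$$
 \sum_K\vartheta(E_K)\ll\prod_{b=1}^r\prod_{i=1}^g(1+q_bs_i)^{1/2}\ll\prod_{b=1}^r\big(q_b^{\,g}\,s_1\cdots s_b\,s_b^{\,g-b}\big)^{1/2}
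 =\prod_{b=1}^rq_b^{\,g/2}s_b^{\frac g2+\frac{r+1}2-b}.
$$
Since $q_1\cdots q_r\asymp d_K^{-1}$, the second bound follows.
\end{proof}

\subsection{The norm of the Poincar\'e series}

Let $\varphi$ be the characteristic function of the set of $Y$ with $\frac12S\le Y^{-1}\le S$, and let $\mu$ be the class attached to $T$ in Section \ref{s:basic}. Put
\begin{align*}
 f(\tau)&=\varphi(Y)(\det Y)^{-w/2}e(\tr(SX))\,\ee_\mu,\\
 (f|\gamma)(\tau)&=\det(C\tau+D)^{-w}\omega(\gamma)^{-1}f(\gamma\tau).
\end{align*}
Then $f$ is invariant under the group $\Gamma_\infty$ of integral translations, and it has compact support modulo $\Gamma_\infty$. So the series $Q=\sum_{\gamma\in\Gamma_\infty\bs\Gamma_g}f|\gamma$ is locally finite, whatever the weight. Unfolding gives
$$
 \langle h_M,Q\rangle=c\,a(F,T)(\det S)^{\frac{g+1-w}2},
$$
with $c>0$ depending only on $g$ and $w$. By the Cauchy--Schwarz inequality and Lemma \ref{l:RS},
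\begin{equation}\label{e:CS}
 \nu(T)\ll P(M)\,(\det S)^{-\frac{g+1}2}\|Q\|^2.
\end{equation}
Unfolding once more,
$$
 \|Q\|^2=2\int\limits_{\Gamma_\infty\bs\H_g}\sum_{\gamma\in\Gamma_\infty\bs\Gamma_g}I_\gamma(\tau)\,d^*\tau,\qquad I_\gamma(\tau)=(\det Y)^w\big\langle(f|\gamma)(\tau),f(\tau)\big\rangle.
$$
By Lemma \ref{l:weil},
\begin{equation}\label{e:Ibound}
 |I_\gamma(\tau)|\le\xi(C)\,\varphi(Y)\,\varphi(\im\,\gamma\tau).
\end{equation}

To $\gamma=\mat ABCD$ we attach the lattice $K=\{x\in\Z^g:Cx=0\}$ and the primitive embedding $\iota:K\to\Z^g$, $x\mapsto Ax$. The pair $(K,\iota)$ depends only on $\Gamma_\infty\gamma\Gamma_\infty$. So the sum of the $I_\gamma$ belonging to a given pair is $\Gamma_\infty$-invariant. Let $I(K,\iota)$ be its integral over $\Gamma_\infty\bs\H_g$.

\begin{lemma}\label{l:isometry}
 We have $I(K,\iota)=0$ unless $S[\iota x]=S[x]$ for all $x\in K$.
\end{lemma}
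\begin{proof}
Let $x\in K\otimes\R$. Then $\gamma(\tau+x\,\T{x})=\gamma\tau+(\iota x)\,\T{(\iota x)}$, and the translation by $x\,\T{x}$ does not change $C\tau+D$. Hence
$$
 I_\gamma(\tau+x\,\T{x})=e(S[\iota x]-S[x])\,I_\gamma(\tau).
$$
The measure on $\Gamma_\infty\bs\H_g$ is invariant under real translations. So if $I(K,\iota)\ne0$, the quadratic form $S[\iota x]-S[x]$ is integer valued on $K\otimes\R$, and hence zero.
\end{proof}

\begin{proposition}\label{p:term}
 Suppose that $K$ has rank $\kappa=g-r$ and that $\iota$ is an isometry onto $K'$. Then $I(K,\iota)=0$ unless $d_K\gg1$, and
 $$
  (\det S)^{-\frac{g+1}2}I(K,\iota)\ll d_K^{\,g+\frac52}\,\vartheta(E_{K'})\,\Delta^{-r/2}N^{\alpha_r}.
 $$
\end{proposition}
\begin{proof}
Write $d=d_K=d_{K'}$, $E=E_K$ and $E'=E_{K'}$.

\textbf{Normalizing $\gamma$.} Choose $V,V'\in\GL(g,\Z)$ whose last $\kappa$ columns are a basis of $K$ and its image under $\iota$, respectively. Replace $\tau$ by $V\tau\,\T{V}$, and $\gamma$ by $\mat{V'^{-1}}{0}{0}{\T{V'}}\gamma\mat V00{\T{V}^{-1}}$. The new $\gamma$ fixes the standard basis vectors of $\Z^{2g}$ numbered $r+1,\ldots,g$. Its lower blocks therefore have the form
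$$
 C=\begin{bmatrix}C_1&0\\0&0\end{bmatrix},\qquad D=\begin{bmatrix}D_1&D_2\\0&1\end{bmatrix},
$$
where $(C_1,D_1)$ is a coprime symmetric pair of size $r$ with $\det C_1\ne0$, and $D_2\in\Z^{r\times\kappa}$. These data determine the coset $\Gamma_\infty\gamma$. The support conditions in \eqref{e:Ibound} become
\begin{equation}\label{e:support}
 \tfrac12S[V]\le Y^{-1}\le S[V],\qquad\tfrac12S[V']\le(\im\,\gamma\tau)^{-1}\le S[V'].
\end{equation}
At $(u,v)\in\R^r\times\R^\kappa$, the forms $S[V]$ and $S[V']$ take the values
$$
 E[u]+S_K[v-\T{p_0}u],\qquad E'[u]+S_K[v-\T{p_0'}u],
$$
for certain $p_0,p_0'\in\R^{r\times\kappa}$.

\textbf{Reduction to degree $r$.} Let $\tau_1=X_1+iY_1$ be the upper left $r\times r$ block of $\tau$. Write the upper right block as $\tau_1p+q$ with $p,q\in\R^{r\times\kappa}$, and the lower right block as $X_2+i(W+Y_1[p])$. Then
$$
 d^*\tau=d^*\tau_1\,dp\,dq\,(\det W)^{-g-1}dW\,dX_2.
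$$
Let $\gamma_1\in\Gamma_r$ have lower blocks $(C_1,D_1)$. We have $(\im\,\gamma\tau)^{-1}=(C\tau+D)Y^{-1}\,\T{(C\bar\tau+D)}$. It follows that $Y^{-1}$ and $(\im\,\gamma\tau)^{-1}$ take the values
$$
 Y_1^{-1}[u]+W^{-1}[v-\T{p}u],\qquad(\im\,\gamma_1\tau_1)^{-1}[u]+W^{-1}[v-\T{p'}u],
$$
where $p'=D_1p-C_1q-D_2$. Setting $u=0$ in \eqref{e:support} gives $\frac12S_K\le W^{-1}\le S_K$. Minimizing over $v$ gives
\begin{equation}\label{e:support1}
 \tfrac12E\le Y_1^{-1}\le E,\qquad\tfrac12E'\le(\im\,\gamma_1\tau_1)^{-1}\le E'.
\end{equation}
Setting $v=\T{p}u$ and $v=\T{p'}u$ gives $S_K[\T{(p-p_0)}]\le E$ and $S_K[\T{(p'-p_0')}]\le E'$. So each of $p$ and $p'$ is confined to a set of volume $O(d^{\kappa/2}(\det S_K)^{-r/2})$.

The variables $X_1$, $q$, $X_2$ run over unit cubes. Multiplication by $C_1$ preserves Haar measure on $(\R/\Z)^{r\times\kappa}$. Hence summing over $D_2$ and integrating over $q$ produces the volume available to $p'$. The integral over $W$ is $O((\det S_K)^{(g+r+1)/2})$. Since $\det S=d\det S_K$, we arrive at
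\begin{equation}\label{e:IJ}
 (\det S)^{-\frac{g+1}2}I(K,\iota)\ll d^{\,\kappa-\frac{g+1}2}(\det S_K)^{-r/2}\,J,
\end{equation}
where
$$
 J=\sum_{(C_1,D_1)}\xi(C)\ {\rm vol}\{\tau_1\in\H_r:\ X_1\bmod1,\ \eqref{e:support1}\text{ holds}\}.
$$
If $r=0$, then $J=d=1$ and we are done.

\textbf{Estimating $J$.} Let $r\ge1$. The classes of pairs $(C_1,D_1)$ under left multiplication by $\GL(r,\Z)$ are parametrized by $\rho=C_1^{-1}D_1\in\Sym(r,\Q)$. For given $\rho$ and $\tau_1$, at most $O(\vartheta(E'))$ pairs in the class satisfy \eqref{e:support1}, by \eqref{e:frames}.

Taking determinants in \eqref{e:support1} gives $\det Y_1\asymp d^{-1}$ and $|B_\rho|\,|\det(\tau_1+\rho)|\ll1$. As $|\det(\tau_1+\rho)|\ge\det Y_1$, this forces $|B_\rho|\ll d$, and in particular $d\gg1$. Combining the integral translates of $\rho$ with the integral over $X_1$, we obtain
$$
 J\ll\vartheta(E')\sum_{\substack{\rho\in\Sym(r,\Q/\Z)\\|B_\rho|\ll d}}\frac{\xi(C)}{|B_\rho|^{r+1}}\int\limits_{\frac12E\le Y_1^{-1}\le E}\ \int\limits_{\Sym(r,\R)}\frac{dX_1\,dY_1}{|\det\tau_1|^{r+1}(\det Y_1)^{r+1}}.
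$$
The integral of $|\det(X_1+i)|^{-s}$ over $\Sym(r,\R)$ converges for $s>r$; see \cite[Theorem 2.1.1]{Hua}. By scaling, the double integral above is a constant times $d^{\,r+1}$. Inserting the factor $(d/|B_\rho|)^{\kappa/2+2}\gg1$ and using \eqref{e:xi} and Lemma \ref{l:local}, we find
$$
 J\ll\vartheta(E')\,d^{\,r+\frac\kappa2+3}N^{-\frac r2+\alpha_r}.
$$
Substituting this into \eqref{e:IJ}, and using $N\det S_K=\Delta/d$, proves the proposition.
\end{proof}

\noindent\textbf{\emph{Proof of Theorem \ref{t:gram}.}}
There are $O(1)$ isometries between two given lattices $K$ and $K'$, and there are none unless $d_K=d_{K'}$. So \eqref{e:CS}, Lemma \ref{l:isometry}, Proposition \ref{p:term} and \eqref{e:dK} give
$$
 \nu(T)\ll\Delta^{5/2}P(M)\sum_{r=0}^g\Delta^{-r/2}N^{\alpha_r}\Big(\sum_Kd_K^{\,g/2}\Big)\Big(\sum_{K'}d_{K'}^{\,g/2}\vartheta(E_{K'})\Big).
$$
Here $K$ and $K'$ have rank $g-r$ and satisfy $d_K,d_{K'}\gg1$. Now apply Lemma \ref{l:count}.\qed

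\section{Bounds for Fourier coefficients}\label{s:global}

We now prove Theorem \ref{t:main}. For $n\le76$ it follows from Hecke's bound, so we assume $n>76$. Write $\Delta=\det T$. A bound of the form
\begin{equation}\label{e:target}
 \nu(T)\ll\Delta^{\beta n+\sqrt n+7}
\end{equation}
implies $a(F,T)\ll\Delta^{\frac k2-(\frac14-\frac\beta2)n+\sqrt n}$. The three parts of the theorem therefore follow from \eqref{e:target} with $\beta=7/22$, $3/10$ and $13/48$ respectively.

\subsection{Arbitrary matrices}

Assume that $T$ is reduced, with diagonal entries $1\le t_1\le\ldots\le t_n$. Let $j$ be the largest even integer not exceeding $0.577\,n$. Then
\begin{equation}\label{e:choice}
 g\le j\le n/\sqrt3,\qquad0.423\,n\le g<0.423\,n+2.
\end{equation}
In the notation of Section \ref{s:poincare} we have $\Delta\asymp t_1\cdots t_n$, $N\asymp t_1\cdots t_j$ and $s_b\asymp t_{n+1-b}$.

We have two estimates for $\nu(T)$. Theorem \ref{t:P}, followed by $g$ applications of Corollary \ref{c:trivial}, gives
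\begin{equation}\label{e:A}
 \nu(T)\ll\Delta^{\sqrt n+5}N^{G(j)/j}\prod_{b=1}^gs_b^{\,b-\frac12}.
\end{equation}
Theorem \ref{t:P} and Theorem \ref{t:gram} with $j_0=j$ show that, for some $r$ with $0\le r\le g$,
\begin{equation}\label{e:B}
 \nu(T)\ll\Delta^{\sqrt n+5}N^{\frac{G(j)}j-\frac r2+\frac{(j-g+r)^2}{8j}}\prod_{b=1}^rs_b^{\,g+\frac12-b}\prod_{b=r+1}^gs_b^{-\frac r2}.
\end{equation}
Leaving aside the factor $\Delta^{\sqrt n+5}$, we regard the right hand sides as monomials in $t_1,\ldots,t_n$. The monomial in \eqref{e:A} has degree $G(j)+g^2/2$. The one in \eqref{e:B} has degree
\begin{equation}\label{e:degB}
 G(j)-\frac{r(j-g)}2+\frac{(j-g+r)^2}8=G(j)+\frac{(j-g-r)^2}8\le G(j)+\frac{(3g-n)^2}8.
\end{equation}
The inequality holds because $0\le j-g\le2g-j=3g-n$.

\medskip
\noindent\textbf{\emph{Proof of part 1 of Theorem \ref{t:main}.}}
Take the geometric mean of \eqref{e:A} and \eqref{e:B} with weights $1/4$ and $3/4$. This gives
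$$
 \nu(T)\ll\Delta^{\sqrt n+5}\,t_1^{c_1}\cdots t_n^{c_n},
$$
where $c_1=\ldots=c_j$ and $c_i\le3g/4\le0.3173\,n+2$ for $i>j$. By \eqref{e:defG}, \eqref{e:choice} and \eqref{e:degB},
$$
 c_1+\ldots+c_n\le\frac{n^2}3-\frac{g^2}8+\frac{3(3g-n)^2}{32}\le0.3178\,n^2+n.
$$
Put $c=\frac7{22}n+2$, and note that $\frac7{22}>0.318$. The inequality
$$
 c_{n-m+1}+\ldots+c_n\le cm
$$
holds for $m\le g$ and for $m=n$. It then holds for $g\le m\le n$ as well, since both sides are affine functions of $m$ in that range. The numbers $\log t_i$ are non-negative and increasing, so summation by parts gives $\sum c_i\log t_i\le c\sum\log t_i$. This is \eqref{e:target} with $\beta=7/22$.\qed

\subsection{Matrices with comparable successive minima}

From now on the minimum of $T$ is at least $\eta\Delta^{1/n}$. Then $t_i\asymp\Delta^{1/n}$ for all $i$.

\medskip
\noindent\textbf{\emph{Proof of part 2 of Theorem \ref{t:main}.}}
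We use \eqref{e:B} alone. By \eqref{e:choice} and \eqref{e:degB}, the degree of its monomial is at most
$$
 \frac{n^2}3-\frac{g^2}4+\frac{(3g-n)^2}8\le0.2977\,n^2+n.
$$
This gives \eqref{e:target} with $\beta=3/10$.\qed

\medskip
For the last part we choose $M$ so that $\D_M$ is nearly cyclic.

\begin{lemma}\label{l:sieve}
 Suppose that $2T$ has rank at least $n-2$ modulo every prime, and let $j<n$. Then there is a lower triangular unipotent $U\in\GL(n,\Z)$, with entries $O(\Delta^\epsilon)$, such that $\D_M$ can be generated by three elements, where $M$ is the upper left $j\times j$ block of $T[U]$.
\end{lemma}
\begin{proof}
Let $\mathbf e_1,\ldots,\mathbf e_n$ be the standard basis. We choose columns $x_1,\ldots,x_j$ one at a time, in such a way that $2M_a=2T[(x_1,\ldots,x_a)]$ has corank at most $3$ modulo every prime. The remaining columns of $U$ are $\mathbf e_{j+1},\ldots,\mathbf e_n$.

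Suppose that $x_1,\ldots,x_a$ have been chosen, and look for
$$
 x_{a+1}=\mathbf e_{a+1}+z_{a+2}\mathbf e_{a+2}+\ldots+z_n\mathbf e_n,\qquad z\in\Z^m,\quad m=n-a-1\ge1.
$$
Adding a vector raises the corank modulo $p$ by at most one. It lowers the corank if the vector is not orthogonal to the radical of $2M_a$ modulo $p$. So we need only consider the primes $p$ at which $2M_a$ has corank $3$. They all divide $\det(2M_a)\ll\Delta^{O(1)}$.

For such a $p$, the radical of $2M_a$ contains a vector $y\in\mathbb F_p^n$ outside the radical of $2T$. The linear form $x\mapsto\T{y}(2T)x$ is non-zero and vanishes on $x_1,\ldots,x_a$. Hence $\T{y}(2T)x_{a+1}$ is a non-zero affine function of $z$ modulo $p$. Its zero set is either empty or a coset of a sublattice of index $p$ in $\Z^m$.

Let $\Pi$ be the set of primes for which the second case occurs. A coset of a sublattice of index $d$ in $\Z^m$ has $Z^m/d+O(Z^{m-1})$ points in $[1,Z]^m$, uniformly in the sublattice. By inclusion and exclusion, the number of $z\in[1,Z]^m$ that avoid all the zero sets is
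$$
 Z^m\prod_{p\in\Pi}\Big(1-\frac1p\Big)+O\big(2^{|\Pi|}Z^{m-1}\big).
$$
This is positive for some $Z\ll4^{|\Pi|}\ll\Delta^\epsilon$.
\end{proof}

\noindent\textbf{\emph{Proof of part 3 of Theorem \ref{t:main}.}}
Now let $j$ be the smallest even integer with $j\ge n/2$. Then $g\le j\le n/\sqrt3$ and $G(j)\le\frac{13}{48}n^2+\frac n2$. Replace the reduced matrix $T$ by the matrix $T[U]$ of Lemma \ref{l:sieve}. Its eigenvalues, and hence those of $M$ and $S$, lie between constant multiples of $\Delta^{1/n-\epsilon}$ and $\Delta^{1/n+\epsilon}$.

Apply Theorem \ref{t:gram} with $j_0=3$. Then $\alpha_r\le3/8$, and
$$
 \Delta^{-r/2}\prod_{b=1}^rs_b^{\,g+\frac{r+1}2-b}\ll\Delta^{\frac{r(g-j)}{2n}+\epsilon}\ll\Delta^\epsilon.
$$
So $\nu(T)\ll\Delta^4P(M)$, and Theorem \ref{t:P} gives \eqref{e:target} with $\beta=13/48$.\qed

\begin{remark}
 In the last proof, passing from $P(M)$ to $\nu(T)$ costs only a bounded power of $\Delta$. If Theorem \ref{t:FJ} held with $\theta_j=0$ for this $j$, the saving $11n/96$ would become $n/8$, half of the conjectured one. Our descent does not give this. The first term of Lemma \ref{l:pack} allows every representation of $M$ at least one extension, and for $j>n/3$ this is the source of the loss $\theta_j$.
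\end{remark}

\end{document}
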